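# Linear multicast needs fields almost as large as the number of receivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every feasible acyclic multicast network with $N$ receivers has a linear solution over every field with at least $N$ elements. Since 2003, the best lower bound has been of order $\sqrt N$. We show that the upper bound is tight up to a logarithmic factor: some networks have no scalar linear solution over any field with fewer than $(1/8-o(1))N/\ln N$ elements. For vector linear codes of arbitrary characteristic we prove a lower bound of $\Omega(N/\log^4N)$. In characteristic two, the upper bound is attained exactly whenever $N$ is a power of two. We also show that networks of treewidth $k$ can require alphabets of size $2^{\Omega(k)}$, even for nonlinear codes. Hence the NC-Minor Conjecture of Yin, Wang, Li, Wang and Xue has no polynomial version at general rates.

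## 1. Introduction

### 1.1 The model

A *network* is a finite directed acyclic multigraph with a source $s$, a set of $N$ receivers, and a positive integer rate $h$. We call its vertices *nodes* and its edges *links*. It is *feasible* if there are $h$ link-disjoint paths from $s$ to each receiver.

In a *code* over a finite alphabet $A$, with $|A|\ge2$, the source holds a message in $A^h$ and every link carries one element of $A$. A link leaving $s$ carries a function of the message. Any other link carries a function of the symbols entering its tail. The code is a *solution* if the symbols entering each receiver determine the message.

A code is *scalar linear* if $A$ is a field and all these functions are $A$-linear. It is *additive* if $A$ is an abelian group and all these functions are homomorphisms. Additive codes include scalar linear codes, vector linear codes (where $A=\mathbb F^L$), and linear codes over finite rings and modules.

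Let $Q(N)$ be the least integer such that every feasible network with at most $N$ receivers has a scalar linear solution over some field of size at most $Q(N)$.

### 1.2 Previous results

**Dependence on the number of receivers.** Feasible networks are solvable [1], and are linearly solvable over all large fields [2, 3]. Jaggi et al. [4] proved that every field of size at least $N$ suffices. Thus $Q(N)\le(1+o(1))N$.

Tavory, Feder and Ron [5] and Rasala Lehman and Lehman [6] proved $Q(N)=\Omega(\sqrt N)$. Fragouli and Soljanin [7] showed that $O(\sqrt N)$ suffices at rate two. Sun, Yin, Li and Long [8] gave further networks that need fields of size $\Omega(\sqrt N)$.

To my knowledge, no lower bound of larger order was known at any rate. The surveys [9, 10] give background, and [10] records the belief that the upper bound $N$ is not tight.

**Dependence on topology.** Yin, Wang, Li, Wang and Xue [11] proposed bounding the field size by the largest clique minor of the underlying undirected graph. Their *NC-Minor Conjecture* says, for prime powers $q$, that $\mathbb F_q$ suffices for networks with no $K_{q+2}$ minor. At rate two they showed it to be almost equivalent to Hadwiger's conjecture, and proved that a field of size $O(t\log t)$ suffices when there is no $K_t$ minor.

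Combined with their reductions, recent results give the order of growth at rate two. The counterexamples to Hadwiger's conjecture [12] make the NC-Minor Conjecture fail by a constant factor for large $q$. The linear Hadwiger theorem of Norin and Steiner (see [13]) shows that size $O(t)$ suffices. These upper bounds do not cover higher rates.

### 1.3 New results

**Theorem 1.** For every integer $q\ge2$ there is a feasible network with at most $8q\ln q+12$ receivers that has no scalar linear solution over any field of size at most $q$. Consequently,
$$
\left(\tfrac18-o(1)\right)\frac{N}{\ln N}\ \le\ Q(N)\ \le\ (1+o(1))N .
$$

Vector linear codes can use much smaller alphabets than scalar codes on particular networks [14]. In the worst case, they save at most a polylogarithmic factor.

**Theorem 2.** For every integer $q\ge2$ there is a feasible network with $O(q\log^4q)$ receivers and rate $O(q\log q)$ that has no additive solution over any abelian group of order at most $q$.

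The worst-case symbol length of linear multicast is therefore $\log_2N-O(\log\log N)$ bits. Previously it was known only to lie between about $\frac12\log_2N$ and $\log_2N$. For binary codes we obtain an exact answer.

**Theorem 3.** For every $k\ge1$ there is an explicit feasible network with $N=2^k$ receivers and rate $k+1$ that has an additive solution over $\mathbb F_2^L$ if and only if $L\ge k$. In particular, it has a scalar linear solution over $\mathbb F_{2^L}$ if and only if $2^L\ge N$.

Our last lower bound applies to all codes, including nonlinear ones.

**Theorem 4.** For every $k\ge3$ there is a feasible network of treewidth at most $k$, and hence with no $K_{k+2}$ minor, in which every solution has alphabet size at least
$$
\tfrac12\left\lfloor(27/23)^{k/2}\right\rfloor-1 .
$$
There is also an explicit feasible network with $88$ nodes and no $K_{11}$ minor that has no solution over any alphabet of size at most $10$.

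For the latter network, the NC-Minor Conjecture predicts a solution over $\mathbb F_9$. Proposition 7 complements Theorem 4 with an exponential upper bound, valid at every rate, in terms of an ordered version of pathwidth.

### 1.4 Method

The upper bound $N$ holds because each receiver forbids at most one value of each coding coefficient. To approach it, we need many different constraints on every coefficient while using few receivers. We achieve this by making one receiver test many vertex-disjoint cycles of an auxiliary graph at once.

The condition imposed by a single cycle is classical in the theory of gain graphs [15], and appears in the Swirl network of [8]. Zero-sum cycles also underlie field-size lower bounds for maximally recoverable codes [16, 17]. The new step is to build unavoidable families of cycles that split into very few vertex-disjoint packings.

## 2. From cycle packings to networks

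Let $G=(V,E)$ be a finite simple graph. A *packing* is a set of pairwise vertex-disjoint cycles of $G$.

A *gain function* over a finite abelian group $A$ assigns an automorphism $g_{uv}$ of $A$ to each ordered pair of adjacent vertices, with $g_{vu}=g_{uv}^{-1}$. A cycle $C$ is *singular* for $g$ if there are elements $Z_v\in A$ for $v\in V(C)$, not all zero, such that
$$
Z_v=g_{uv}Z_u\qquad\text{for every edge }uv\text{ of }C.
$$
If $A$ is a field and the gains are scalars, this says that the product of the gains around $C$ is $1$.

**Lemma 5.** Let $G$ have maximum degree at most $\Delta\ge1$, and let $\mathcal C_1,\dots,\mathcal C_r$ be packings. There is a feasible network of rate $|V|$, with at most $r+4\Delta-2$ receivers, that has the following property. Every additive solution over $A$ yields a gain function over $A$ for which no cycle in $\bigcup_i\mathcal C_i$ is singular. A scalar linear solution yields scalar gains.

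*Proof.* For each $v\in V$, create a node $z_v$ and one link $s\to z_v$. For each edge $e=uv$, create nodes $m_e,y_e$ and links
$$
z_u\to m_e,\qquad z_v\to m_e,\qquad m_e\to y_e .
$$

A *selection* is a set $W\subseteq V$ together with an injection $\phi:W\to E$ such that $v$ is an end of $\phi(v)$. The receiver of this selection has one link from $y_{\phi(v)}$ for each $v\in W$, and one link from $z_v$ for each $v\notin W$. Such a receiver $t$ has $|V|$ link-disjoint paths from the source:
$$
s\to z_v\to m_{\phi(v)}\to y_{\phi(v)}\to t\quad(v\in W),
\qquad s\to z_v\to t\quad(v\notin W).
$$

We include receivers for the following selections.

1. Partition $E$ greedily into at most $2\Delta-1$ matchings, and orient the edges arbitrarily. Each matching gives two selections. One maps each tail to its edge, and the other maps each head to its edge.
2. For each packing, orient its cycles cyclically and map every vertex on them to the edge leaving it.

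The network is feasible and has at most $r+4\Delta-2$ receivers.

Consider an additive solution. Let $Z_v$ be the symbol on $s\to z_v$, and $Y_e$ the symbol on $m_e\to y_e$. All received symbols are functions of $Z=(Z_v)_{v\in V}$. The homomorphism from messages to $Z$ is therefore injective. Since the rate is $|V|$, it is a bijection onto $A^V$. Decodability now gives, for every included selection and every $Z\in A^V$,
$$
\bigl(Y_{\phi(v)}=0\text{ for all }v\in W,\ \text{ and }\ Z_v=0\text{ for all }v\notin W\bigr)
\ \Longrightarrow\ Z=0. \tag{1}
$$

For $e=uv$ we have $Y_e=\alpha_{e,u}Z_u+\alpha_{e,v}Z_v$, where the coefficients are endomorphisms of $A$. Take the selection of the first kind in which $\phi(u)=e$, and apply (1) to vectors $Z$ supported on $u$. No other edge of the matching contains $u$, so $\alpha_{e,u}$ is injective. Thus every coefficient is an automorphism.

Define $g_{uv}=-\alpha_{e,v}^{-1}\alpha_{e,u}$. This is a gain function, and it is scalar if the code is scalar linear. Moreover, $Y_e=0$ if and only if $Z_v=g_{uv}Z_u$.

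Suppose that $C\in\mathcal C_i$ is singular, and extend its witness $Z$ by zero outside $C$. Then $Y_e=0$ on every edge of $C$. The other cycles of $\mathcal C_i$ are vertex-disjoint from $C$, so $Y_e=0$ on their edges too. This contradicts (1) for the selection of $\mathcal C_i$. ∎

## 3. Scalar codes: proof of Theorem 1

Put
$$
d=\lfloor4q\ln q\rfloor+1 .
$$
We first construct a system of linear inequations with no solution in any small cyclic group. We then realize its inequations as cycles forming $2d$ packings in a graph of maximum degree three.

### 3.1 An unsatisfiable system

Let $M$ be a large integer. For each vertex $u$ of the hypercube $\{0,1\}^d$, take a set $X_u$ of $2M+2q^2$ *variables*. These sets are pairwise disjoint. Write $X$ for their union.

Fix an order for the two ends of each hypercube edge. A *quadruple on the edge $uv$* is a tuple $(a,a',b,b')$ with distinct $a,a'\in X_u$ and distinct $b,b'\in X_v$. It is *balanced* for a labeling $w:X\to\mathbb Z_m$ if
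$$
w(a)+w(b)=w(a')+w(b').
$$

**Lemma 6.** If $M$ is large enough, one can choose $M$ pairwise disjoint quadruples on each hypercube edge so that the following holds. For every $1\le m\le q-1$ and every $w:X\to\mathbb Z_m$, some chosen quadruple is balanced.

Quadruples on different edges may share variables.

*Proof.* On each edge, choose the quadruples one after another. Each is uniform among the quadruples disjoint from those already chosen on that edge.

Fix $m$ and $w$, and condition on all choices before some step on the edge $uv$. At least $2q^2$ variables are available in each of $X_u$ and $X_v$. First sample $a,a',b,b'$ independently and uniformly from the respective available sets, allowing repetitions. The sums $w(a)+w(b)$ and $w(a')+w(b')$ are independent and identically distributed in $\mathbb Z_m$. By Cauchy–Schwarz, they agree with probability at least $1/m$.

The probability that $a=a'$ or $b=b'$ is at most $1/q^2$. The actual choice is this sample conditioned on having no repetition. It is therefore balanced with probability at least
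$$
\frac1{q-1}-\frac1{q^2}\ge\frac1q .
$$

There are $d2^{d-1}M$ steps. Hence the probability that no chosen quadruple is balanced is at most $\exp(-d2^{d-1}M/q)$. There are at most $q^{|X|+1}$ pairs $(m,w)$. The natural logarithm of the resulting union bound is
$$
2^dM\left(2\ln q-\frac d{2q}\right)+(2^{d+1}q^2+1)\ln q .
$$
Since $d>4q\ln q$, this is negative for large $M$. ∎

Fix quadruples as in Lemma 6. Each variable lies in at most $d$ of them.

### 3.2 Realizing the quadruples as cycles

For each variable $c$, take a directed cycle $C_c$ of length $4d$. Initially these cycles are disjoint. Call every second edge of $C_c$ a *port*. There are $2d$ ports, and each vertex lies on exactly one.

For each chosen quadruple $R=(a,a',b,b')$, consider the sequence of oriented cycles
$$
C_a,\quad C_b,\quad -C_{a'},\quad -C_{b'}, \tag{2}
$$
where a minus sign reverses the orientation. For each of the three consecutive pairs in (2), *glue* the two cycles by identifying an unused port of one with an unused port of the other, together with their ends. Make the identification so that the two oriented cycles traverse the common edge in opposite directions. A variable needs at most two ports per quadruple, so there are enough ports.

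Let $G$ be the resulting undirected graph. Each original vertex is identified with at most one other vertex, so two cycles $C_c,C_{c'}$ meet only if they were glued directly. This gives the following property.

> **(P)** If $c\ne c'$ and $C_c$ meets $C_{c'}$, then $c\in X_u$ and $c'\in X_v$ for adjacent hypercube vertices $u,v$. Moreover, $c$ and $c'$ are consecutive in (2) for a quadruple on that hypercube edge.

Quadruples on one hypercube edge are disjoint, so two cycles are glued at most once. It follows that $G$ is simple and has maximum degree three.

By (P), nonconsecutive cycles in (2) are disjoint. Indeed, $a,a'$ belong to the same set $X_u$, and $b,b'$ belong to the same set $X_v$. Also, $R$ is the only quadruple on $uv$ containing $a$, and $a,b'$ are not consecutive in it.

The four cycles in (2) thus form a chain glued along three disjoint edges. Deleting these three edges leaves a single oriented cycle $D_R$. As signed sums of edges,
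$$
D_R=C_a+C_b-C_{a'}-C_{b'}. \tag{3}
$$

### 3.3 Splitting the cycles into packings

We use the standard strong edge coloring of the hypercube (see [18]). Give the edge joining $x$ and $x+e_i$ the color
$$
\Bigl(i,\ \sum_{j\ne i}x_j\bmod2\Bigr).
$$
There are $2d$ colors. Two distinct edges of the same color differ in at least two coordinates other than $i$. Hence no end of one is equal or adjacent to an end of the other.

Give $D_R$ the color of the hypercube edge of $R$. We claim that cycles $D_R,D_{R'}$ of the same color, with $R\ne R'$, are vertex-disjoint. By (P), it suffices to check two cases.

- If $R,R'$ lie on different hypercube edges, then their variables lie over distinct, nonadjacent hypercube vertices.
- If they lie on the same hypercube edge, then they have no common variable, and no quadruple on that edge contains a variable from each.

Thus the cycles $D_R$ form $2d$ packings. Lemma 5 with $\Delta=3$ gives a feasible network with at most
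$$
2d+10\le8q\ln q+12
$$
receivers.

Suppose this network has a scalar linear solution over a field $\mathbb F$ with $|\mathbb F|\le q$. Lemma 5 gives gains in $\mathbb F^\times$ for which no $D_R$ is singular. Identify $\mathbb F^\times$ with $\mathbb Z_m$, where $m=|\mathbb F|-1$, and let $w(c)$ be the total gain around $C_c$. By Lemma 6, some quadruple $R$ is balanced for $w$. By (3), the total gain around $D_R$ is trivial. So $D_R$ is singular, a contradiction.

The lower bound on $Q(N)$ follows by taking the largest $q$ with $8q\ln q+12\le N$. The upper bound follows from [4] and the prime number theorem. ∎

## 4. Additive codes: proof of Theorem 2

The preceding proof used commutativity when it added gains according to (3). For arbitrary automorphisms we use a different graph.

Put $k=\lceil\log_2q\rceil+3$ and $n=2^k$. Then $k\ge4$ and $8q\le n<16q$.

### 4.1 The graph

Let $G$ be the layered de Bruijn graph with vertices $(j,x)$, where $0\le j\le2k$ and $x\in\{0,1\}^k$. Its edges join
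$$
(j,x_1x_2\cdots x_k)\quad\text{to}\quad(j+1,x_2\cdots x_kb)
\qquad(j<2k,\ b\in\{0,1\}).
$$
It has maximum degree four and $4kn$ edges.

A binary word $w$ of length $3k$ defines a path $P(w)$ whose vertex in layer $j$ is $(j,w_{j+1}\cdots w_{j+k})$. If $w$ is uniformly random, this vertex is uniform in its layer.

Let $x,u,u',y\in\{0,1\}^k$ with $u\ne u'$. Let $i$ and $i'$ be the first and last positions at which the concatenations $xuy$ and $xu'y$ differ. Then $k+1\le i\le i'\le2k$.

A differing position $p$ separates the two paths in layers $p-k,\dots,p-1$, and all these intervals contain $k$. Hence the paths differ in exactly the layers $i-k,\dots,i'-1$. They split once and rejoin once. Let $C(x,u,u',y)$ be the cycle so formed. It has at most two vertices in each layer.

### 4.2 Random packings

Set
$$
r=288qk^4,\qquad M=\left\lceil\frac n{8k+4}\right\rceil\ge\frac n{9k}.
$$
Build each of $r$ packings by $M$ trials. In a trial, choose $x,u,u',y$ independently and uniformly. Add $C(x,u,u',y)$ to the current packing if $u\ne u'$ and this cycle is vertex-disjoint from the cycles already in that packing.

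Fix an abelian group $A$ with $2\le|A|\le q$ and a gain function $g$ over $A$.

**Claim.** Conditional on all earlier trials, a trial adds a cycle singular for $g$ with probability at least $1/(8q)$.

*Proof.* Let $U$ be the set of vertices covered by the current packing. Each layer contains at most $2(M-1)<n/(4k+2)$ vertices of $U$. By a union bound over the $2k+1$ layers, a uniformly random path $P(w)$ avoids $U$ with probability at least $1/2$.

Fix $a\in A\setminus\{0\}$. Let $\tau(w)$ be the result of applying the successive gains along $P(w)$ to $a$. For $c\in A$, define
$$
p_c(x,y)=\Pr_u\bigl[P(xuy)\text{ avoids }U\text{ and }\tau(xuy)=c\bigr].
$$
Let $\mathcal E$ be the event that both $P(xuy)$ and $P(xu'y)$ avoid $U$ and that $\tau(xuy)=\tau(xu'y)$. Given $x,y$, the words $u,u'$ are independent. By Cauchy–Schwarz,
$$
\Pr[\mathcal E]
=\mathbb E_{x,y}\sum_{c\in A}p_c(x,y)^2
\ge\frac1q\Bigl(\mathbb E_{x,y}\sum_{c\in A}p_c(x,y)\Bigr)^2
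\ge\frac1{4q}.
$$
Since $\Pr[u=u']=1/n\le1/(8q)$, with probability at least $1/(8q)$ we have both $\mathcal E$ and $u\ne u'$. In that case the cycle is added.

It remains to see that this cycle is singular. Transport $a$ along both paths. The transported values agree where the paths split. They also agree where the paths rejoin, since they agree at the end and the gains along the common final segment are invertible. They therefore give a consistent nonzero assignment on the cycle. ∎

By the claim, the probability that no selected cycle is singular for $g$ is at most
$$
\exp\bigl(-rM/(8q)\bigr)\le\exp(-4k^3n).
$$

### 4.3 The union bound

By the classification of finite abelian groups, there are at most $m$ of order $m$ up to isomorphism. Hence there are at most $q^2\le2^{2k}$ choices of $A$.

Each such group has a generating set of size at most $\log_2q$, so it has at most $q^{\log_2q}\le2^{k^2}$ automorphisms. As $G$ has $4kn$ edges, the number of pairs $(A,g)$ is at most
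$$
2^{2k+4k^3n}<\exp(4k^3n).
$$
Thus, for some choice of the packings, every pair $(A,g)$ has a singular cycle in one of them.

Lemma 5 now gives a feasible network with no additive solution over any group of order at most $q$. It has at most $r+14=O(q\log^4q)$ receivers, and its rate is $(2k+1)n=O(q\log q)$. ∎

## 5. Binary codes: proof of Theorem 3

Write $[k]=\{1,\dots,k\}$. Create nodes $z_i,m_i,y_i$ for $0\le i\le k$, with links $s\to z_i$ and $m_i\to y_i$. For each $i\in[k]$, add the links
$$
z_0\to m_i,\qquad z_i\to m_i,\qquad z_i\to m_0 .
$$
There is one receiver $t_S$ for each $S\subseteq[k]$.

- The receiver $t_\varnothing$ has links from $z_0,y_1,\dots,y_k$.
- For $S\ne\varnothing$, the receiver $t_S$ has links from $y_0$, from $y_i$ for $i\in S$, and from $z_i$ for $i\in[k]\setminus S$.

**Feasibility at rate $k+1$.** For $t_\varnothing$, route from $z_0$ directly and from each other $z_i$ through $y_i$. For $S\ne\varnothing$, pick $j\in S$. Route from $z_0$ through $y_j$, from $z_j$ through $y_0$, from $z_i$ through $y_i$ for $i\in S\setminus\{j\}$, and from the remaining $z_i$ directly. These paths are link-disjoint.

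By [4], there is a scalar linear solution over $\mathbb F_{2^L}$ whenever $L\ge k$. It is an additive solution over $\mathbb F_2^L$.

**The lower bound.** Suppose there is an additive solution over $A=\mathbb F_2^L$ with $L<k$. Let $Z_i$ and $Y_i$ be the symbols entering $z_i$ and $y_i$. As in Lemma 5, the vector $Z=(Z_0,\dots,Z_k)$ ranges over all of $A^{k+1}$. For suitable endomorphisms of $A$,
$$
Y_i=\alpha_iZ_0+\beta_iZ_i\quad(i\in[k]),
\qquad Y_0=\sum_{i=1}^k\gamma_iZ_i .
$$
Each $\beta_i$ is invertible, because $t_\varnothing$ must distinguish every nonzero $Z$ supported on coordinate $i$ from zero.

Fix $a\ne0$ in $A$ and put $b_i=-\beta_i^{-1}\alpha_i a$. The $k$ vectors $\gamma_i b_i\in\mathbb F_2^L$ are linearly dependent over $\mathbb F_2$. So there is a nonempty $S\subseteq[k]$ with $\sum_{i\in S}\gamma_i b_i=0$.

Take $Z_0=a$, $Z_i=b_i$ for $i\in S$, and $Z_i=0$ otherwise. Then $Z\ne0$, but every symbol entering $t_S$ is zero. This is a contradiction. ∎

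**Remark.** The same network is solvable over $\mathbb F_p$ for every prime $p>k$. With all coefficients equal to $1$, a receiver $t_S$ with $S\ne\varnothing$ computes $|S|Z_0$ and then all of $Z$, and $t_\varnothing$ decodes directly. Restricting to characteristic two can therefore increase the required field size exponentially.

## 6. Graph minors

### 6.1 Proof of Theorem 4

Sets $B_1,\dots,B_n\subseteq[k]$ are *cover-free* if $B_c\not\subseteq B_a\cup B_b$ for all distinct $a,b,c$; see [19]. Given such a family with $n\ge3$, we construct a network of treewidth at most $k$ that requires an alphabet of size at least $n-1$.

Set $h=n-2$. Create relays $r_1,\dots,r_n$, each with one link from $s$. Create hubs $v_1,\dots,v_k$, with a link $r_a\to v_p$ whenever $p\in B_a$. For every pair $\{a,b\}\subseteq[n]$, create a receiver $t_{ab}$ with $h$ parallel links from each hub $v_p$ with $p\notin B_a\cup B_b$.

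*Feasibility.* For each $c\notin\{a,b\}$, choose $p\in B_c\setminus(B_a\cup B_b)$ and use a path $s\to r_c\to v_p\to t_{ab}$. The parallel links allow these $n-2$ paths to be link-disjoint.

*Treewidth.* Take the central bag $\{s,v_1,\dots,v_k\}$. Every other node has all its neighbors in this bag. It has at most $k$ neighbors, since cover-freeness implies $B_a\ne[k]$. Attach one bag for each such node, consisting of the node and its neighbors. This is a tree decomposition of width $k$.

*Alphabet size.* Consider any solution over $A$, and let $X_c$ be the symbol entering $r_c$. Neither $r_a$ nor $r_b$ has a path to $t_{ab}$. Hence every $n-2$ coordinates of $(X_1,\dots,X_n)$ determine the message. These words form a code of size $|A|^{n-2}$ and minimum Hamming distance at least three. Their Hamming balls of radius one are disjoint, so
$$
|A|^{n-2}\bigl(1+n(|A|-1)\bigr)\le|A|^n .
$$
It follows that $|A|\ge n-1$.

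*Large cover-free families.* We recall the standard deletion argument. Choose $n_0=\lfloor(27/23)^{k/2}\rfloor$ random subsets of $[k]$, including every element independently with probability $1/3$. For distinct $a,b,c$,
$$
\Pr[B_c\subseteq B_a\cup B_b]=(23/27)^k .
$$
The expected number of violating pairs $(c,\{a,b\})$ is at most $\frac12n_0^3(23/27)^k\le n_0/2$. Deleting one set for each violation leaves, for some outcome, a cover-free family of size at least $n_0/2$. If it has fewer than three members, use three singletons instead. This proves the first assertion.

*The explicit example.* Take the $12$ lines of the affine plane of order three, which has $9$ points. Each line has three points, and two other lines cover at most two of them. The resulting network has $1+12+9+66=88$ nodes and treewidth at most $9$. It has no $K_{11}$ minor, and every solution has $|A|\ge11$. ∎

### 6.2 An upper bound at every rate

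Order the links $e_1,e_2,\dots$ so that every link follows all links entering its tail. A node is *active at step $i$* if it is incident with some $e_j$ with $j\le i$ and with some $e_{j'}$ with $j'\ge i$. The *ordered width* of the network is the minimum, over such orders, of the largest number of nodes active at one step.

**Proposition 7.** A feasible network of ordered width $w$ has a scalar linear solution over every field $\mathbb F_q$ with $q\ge2^{w-2}$.

*Proof.* We use a cut version of the greedy method of [4], assigning coding vectors to the links in an optimal order.

Let $U_s=\mathbb F_q^h$. For $v\ne s$, let $U_v$ be the span of the vectors already assigned to links entering $v$. For a node set $X$, put $U(X)=\sum_{v\in X}U_v$, and let $\rho(X)$ be the number of unprocessed links entering $X$ from outside. We maintain
$$
\dim U(X)+\rho(X)\ge h\qquad\text{whenever }X\text{ contains a receiver}. \tag{4}
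$$
Initially, (4) follows from feasibility. At the end, it says that every receiver can decode.

Let $u\to v$ be the next link. Call a set $X$ containing a receiver *critical* if $v\in X$, $u\notin X$, and equality holds in (4). To preserve (4), it suffices to choose a vector of $U_u$ outside $U(X)$ for every critical $X$.

For a critical $X$ we have $U_u\not\subseteq U(X)$. Otherwise $X\cup\{u\}$ would violate (4): all links into $u$ have been processed, so $\rho(X\cup\{u\})\le\rho(X)-1$.

We next count the subspaces $U(X)$. Call a node *finished* if all its incident links have been processed. A critical set has $\dim U(X)<h$, so it contains neither $s$ nor a finished receiver. Removing its finished nodes therefore leaves a set that contains a receiver and has the same value of $\rho$. By (4), the removal does not change $U(X)$.

A node other than $s$ that is neither active nor finished has zero subspace. Thus $U(X)$ is determined by the active nodes in $X$. Since $v\in X$ and $u\notin X$, there are at most $2^{w-2}\le q$ possibilities.

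A vector space over $\mathbb F_q$ is not a union of $q$ or fewer proper subspaces. A suitable vector therefore exists. ∎

The networks of Section 6.1 have ordered width at most $k+2$: process the links one relay at a time, and then one receiver at a time. The worst-case alphabet size for networks of ordered width $w$ is consequently $2^{\Theta(w)}$, both for linear codes and for arbitrary codes.

## 7. What remains open

Theorem 1 determines $Q(N)$ only up to a factor $O(\log N)$. Theorems 1–3 do not apply to arbitrary nonlinear codes. Theorem 4 shows that any bound on the alphabet size depending only on an excluded clique minor must be at least exponential, but I do not prove that such a bound exists at all rates. In particular, these results do not decide whether $\mathbb F_3$ suffices for every planar network.
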